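\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\cat}{cat_{LS}}
\DeclareMathOperator{\syscat}{cat_{sys}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\sysh}{sysh}
\DeclareMathOperator{\pisys}{sys\pi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\title[Open covers, cohomological dimension, and systoles]
{Open covers, cohomological dimension, and systolic category}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
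By a theorem of Dranishnikov, Katz, and Rudyak, a product of systoles
that bounds the volume of a closed manifold~$M$ from below has at most
\[
\tfrac12(\dim M+\cd(\pi_1M))
\]
factors.  We give a short proof by stretching the metric along a
partition of unity.  It uses neither the Eilenberg--Ganea theorem nor
piecewise linear metrics.  The same construction shows that systolic
category is at most Lusternik--Schnirelmann category in every
dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Systolic inequalities and open covers}
\label{s:intro}

In 1983, M.~Gromov~\cite{Gr} showed that the volume of an essential
$n$-manifold is bounded below by a constant times the~$n$-th power of
its~$1$-systole.  He also found bounds involving systoles of several
dimensions.  M.~Katz and Yu.~Rudyak~\cite{KR1} named the largest
possible number of factors in such a bound the systolic category,
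$\syscat$, and began comparing it with the Lusternik--Schnirelmann
(LS) category,~$\cat$.

Our main purpose is to give a simple proof of the following theorem of
A.~Dranishnikov, Katz, and Rudyak \cite[Theorems~1.1 and~4.2]{DKR}.
Manifolds are smooth and connected, and need not be orientable.

\begin{theorem}[Dranishnikov--Katz--Rudyak]
\label{t:cd}
If the fundamental group of a closed~$n$-manifold~$M$ has
cohomological dimension~$d\le n$, then
\[
\syscat M\le\frac{n+d}{2}.
\]
\end{theorem}

The proof in \cite{DKR} maps~$M$ to a~$d$-dimensional simplicial
complex with the same fundamental group.  The complex is supplied by
the Eilenberg--Ganea theorem~\cite{EG}, with an additional retraction
argument in the exceptional case~$d=2$.  A piecewise linear metric is
then pulled back and scaled, following I.~Babenko~\cite{Ba}.

We keep the strategy of \cite{DKR}, which is to stretch~$M$ in at
most~$d$ directions and count the~$1$-dimensional factors, but we
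dispense with the complex.  All we need is a cover of~$M$ by~$d+1$
open sets whose loops contract in~$M$.  Such a cover exists over an
arbitrary model of~$K(\pi,1)$, so that no realization theorem is
needed for~$d\ge2$, and~$d=2$ is not exceptional.  The stretched
metric is given by an explicit smooth formula, so there is nothing to
triangulate or to smooth, and its systoles are estimated directly
on~$M$.  As in \cite{DKR}, we rely on elementary obstruction theory,
on the freeness of groups with~$d=1$, and on the positivity of
systoles.

The same formula, applied to a categorical cover, yields a second
result.

\begin{theorem}
\label{t:ls}
Every closed manifold~$M$ satisfies~$\syscat M\le\cat M$.
\end{theorem}

This inequality was proved in dimensions up to~$3$ in \cite{KR1,KR2},
and for orientable~$4$-manifolds in \cite[Theorem~1.2]{DKR}.  The
general statement is recorded as a conjecture of Katz in \cite{DR},
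where its stable version is obtained in dimensions up to~$5$.  We are
not aware of an earlier proof.

We now recall the definitions from \cite{KR2,DKR}.  Chains are
Lipschitz singular chains.  The volume of~$\sum a_\sigma\sigma$ is
$\sum|a_\sigma|\vol(\sigma)$, where~$\vol(\sigma)$ is the integral of
the Jacobian of~$\sigma$.  An infimum over the empty set is infinite.

\begin{definition}
Let~$g$ be a Riemannian metric on~$M$.  The homotopy systole
$\pisys_1$ is the infimum of lengths of noncontractible loops.  The
homology systole~$\sysh_k$ with coefficients in~$A$ is the infimum of
volumes of~$k$-cycles that are nonzero in~$H_k(\,\cdot\,;A)$.  The
stable systole~$\stsys_k$ is the infimum of
\[
\|\alpha\|=\lim_{q\to\infty}\frac1q\inf\{\vol(z): [z]=q\alpha\}
\]
over the classes~$\alpha\in H_k(M;\Z)$ of infinite order.  Put
\[
\sys_1(g)=\min\{\pisys_1(g),\stsys_1(g)\}.
\]
For~$k\ge2$, let~$\sys_k(g)$ be the infimum of~$\stsys_k(g)$ and of
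the homology~$k$-systoles of all regular covering spaces of~$M$, with
$A=\Z$ or~$\Z_2$.
\end{definition}

By \cite[Section~6]{KR2}, every metric~$g$ on a closed manifold
satisfies
\begin{equation}
\label{e:pos}
\sys_k(g)>0\quad\text{for all }k\ge1.
\end{equation}

\begin{definition}
A partition~$n=k_1+\dots+k_r$ into positive integers is
\emph{categorical} for~$M$ if there is a constant~$C(M)$ such that
\begin{equation}
\label{e:main}
\sys_{k_1}(g)\cdots\sys_{k_r}(g)\le C(M)\vol(M,g)
\end{equation}
for every metric~$g$.  The largest~$r$ that occurs is the
\emph{systolic category}~$\syscat M$.
\end{definition}

In Section~\ref{s:metric} we write down the metrics.  In
Section~\ref{s:cd} we prove Theorem~\ref{t:cd}.  Section~\ref{s:ls},
which is not needed for that proof, is devoted to Theorem~\ref{t:ls}.

\section{Stretching along a partition of unity}
\label{s:metric}

Fix a metric~$g$ on~$M$, an open cover~$U_0,\dots,U_m$ of~$M$, and a
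smooth partition of unity~$\varphi_0,\dots,\varphi_m$ with
$\supp\varphi_i\subset U_i$.  For~$t\ge1$, consider the smooth metric
\begin{equation}
\label{e:gt}
g_t=g+t^2\sum_{i=0}^m d\varphi_i^2 .
\end{equation}
Below,~$c$ and~$C$ denote positive constants independent of~$t$.  For
every tangent vector~$v$ we have
\begin{equation}
\label{e:lip}
|v|_g\le|v|_{g_t}\quad\text{and}\quad
|d\varphi_i(v)|\le |v|_{g_t}/t .
\end{equation}
Since~$\sum d\varphi_i=0$, the quadratic form~$\sum d\varphi_i^2$ has
at most~$m$ nonzero eigenvalues with respect to~$g$ at each point.  By
compactness they have a common upper bound~$\Lambda$.  Hence
\begin{equation}
\label{e:vol}
\vol(M,g_t)\le(1+\Lambda t^2)^{m/2}\vol(M,g)\le Ct^m .
\end{equation}

Open covers and collapsing metrics are also linked, by way of maps to
nerves, in the work of Babenko and S.~Sabourau~\cite{BS} on minimal
volume entropy.

\section{Cohomological dimension and the~$1$-systole}
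\label{s:cd}

Let~$\pi=\pi_1M$.  The equality~$\cd\pi=d$ implies that the cohomology
of~$K(\pi,1)$ vanishes above degree~$d$, for all local coefficients.
The following lemma is classical, cf.~\cite{EG}.  We prove it by the
join method of A.~Schwarz~\cite{Sch}.

\begin{lemma}
\label{l:cover}
If~$\cd\pi=d$, then~$M$ has an open cover~$U_0,\dots,U_d$ such that
every loop in each~$U_i$ is contractible in~$M$.
\end{lemma}

\begin{proof}
If~$d=0$, then~$\pi$ is trivial and we take~$U_0=M$.  Let~$d\ge1$.
The join~$J$ of~$d+1$ copies of the discrete set~$\pi$ is
$(d-1)$-connected~\cite{Mi}.  Its points are the formal convex
combinations~$\sum_{i=0}^d u_i\gamma_i$ with~$\gamma_i$ in the~$i$-th
copy of~$\pi$, and~$\pi$ acts on it by left translation.

Let~$B$ be a CW complex of type~$K(\pi,1)$, with universal cover~$E$.
The bundle~$E\times_\pi J\to B$ has a section.  Indeed, for~$d\ge2$
the fiber is simply connected, and the successive obstructions lie in
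the groups~$H^{j+1}(B;\pi_j(J))$ with local coefficients
\cite[Chapter~VI]{Wh}.  These vanish for~$j<d$ by the connectivity
of~$J$, and for~$j\ge d$ because~$\cd\pi=d$.  For~$d=1$ we use
J.~Stallings' theorem~\cite{St} that a finitely generated group of
cohomological dimension one is free.  We can then take~$B$ to be a
graph, and a section exists because~$J$ is path connected.

A section amounts to an equivariant map~$E\to J$.  Composing it with a
lift~$\widetilde M\to E$ of the classifying map, we obtain an
equivariant map
\[
\widetilde M\to J,\qquad x\mapsto\sum u_i(x)\gamma_i(x).
\]
The functions~$u_i$ are invariant, so they descend to~$M$, and the
open sets~$U_i=\{u_i>0\}$ cover~$M$.  Over~$U_i$ the
function~$\gamma_i$ is locally constant.  Thus if a loop in~$U_i$
lifts to a path from~$x$ to~$\gamma x$, then
$\gamma_i(x)=\gamma_i(\gamma x)=\gamma\,\gamma_i(x)$, and
so~$\gamma=1$.
\end{proof}

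\begin{proof}[Proof of Theorem~\ref{t:cd}]
Let~$g_t$ be the metric~\eqref{e:gt} associated with the cover of
Lemma~\ref{l:cover}.  We claim that
\begin{equation}
\label{e:sys1}
\sys_1(g_t)\ge ct .
\end{equation}

Consider a loop of~$g_t$-length less than~$t/(d+1)$.  At its base
point, some~$\varphi_i$ is at least~$1/(d+1)$.  By~\eqref{e:lip},
this~$\varphi_i$ stays positive along the loop.  The loop therefore
lies in~$U_i$ and is contractible.  Thus~$\pisys_1(g_t)\ge t/(d+1)$.

For the stable systole, fix closed~$1$-forms representing a basis
of~$H^1(M;\Z)$, and let~$\omega$ be one of them.  On~$U_i$ it has no
periods, so there~$\omega=dh_i$.  As in the \v Cech--de~Rham
complex~\cite{BT}, it is cohomologous to
\[
\eta=\omega-d\Bigl(\sum\varphi_ih_i\Bigr)=-\sum h_i\,d\varphi_i .
\]
Each~$h_i$ is bounded on the compact set~$\supp\varphi_i$,
so~\eqref{e:lip} gives~$|\eta|_{g_t}\le C/t$, with one constant~$C$
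for the whole basis.  A class~$\alpha\in H_1(M;\Z)$ of infinite order
pairs to a nonzero integer with one of these forms~$\eta$.  Every
cycle representing~$q\alpha$ then has~$g_t$-length at least~$qt/C$.
Thus~$\stsys_1(g_t)\ge t/C$, which proves~\eqref{e:sys1}.

Now take a categorical partition with~$r$ parts, of which~$e$ are
equal to~$1$.  Since~$g_t\ge g$, we have
$\sys_k(g_t)\ge\sys_k(g)>0$ for all~$k$.  Substituting~\eqref{e:sys1}
and~\eqref{e:vol} into~\eqref{e:main} gives~$ct^e\le Ct^d$ for
all~$t\ge1$, so~$e\le d$.  The other parts are at least~$2$, and
therefore
\[
n\ge e+2(r-e)\ge 2r-d. \qedhere
\]
\end{proof}

\section{Categorical covers and higher systoles}
\label{s:ls}

Let~$m=\cat M$, so that~$M$ has a cover by~$m+1$ open
sets~$U_0,\dots,U_m$, each contractible in~$M$.  Let~$g_t$ be the
associated metric~\eqref{e:gt}.  We will show that now all the
systoles grow at least linearly in~$t$.  To do so, we compress a cycle
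in many different ways and pick the best one, an averaging device in
the spirit of H.~Federer and W.~Fleming~\cite{FF}.

Fix a point~$p\in M$, and let~$t=(m+1)N$ with~$N$ a positive integer.
The functions~$f_i=t\varphi_i$ are~$1$-Lipschitz for~$g_t$, and
$\max_if_i\ge N$ everywhere.  For~$j=1,\dots,N$, put
\[
\lambda_j=\min\{1,\,2|f_0-j|,\dots,2|f_m-j|\},\qquad
W_j=\{\lambda_j<1\}.
\]
A real number is within distance less than~$\frac12$ of at most one
integer.  Hence each point of~$M$ lies in at most~$m+1$ of the
sets~$W_j$.

\begin{lemma}
\label{l:maps}
There is a constant~$L$, independent of~$N$, such that for each~$j$
there is an~$L$-Lipschitz map~$F_j:(M,g_t)\to(M,g)$ which is homotopic
to the identity and sends~$M\setminus W_j$ to~$p$.
\end{lemma}

\begin{proof}
Choose, once and for all, smooth homotopies
$H_i:U_i\times[0,1]\to M$ with~$H_i(x,0)=x$ and~$H_i(x,1)=p$.
Given~$j$, consider the closed sets
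\[
D_i=\{f_i\ge j\}\cap\bigcap_{l<i}\{f_l\le j\}\subset\supp\varphi_i .
\]
They cover~$M$, since~$x\in D_i$ for the least~$i$ with
$f_i(x)\ge j$.  If~$x\in D_l\cap D_i$ with~$l<i$, then~$f_l(x)=j$,
and so~$\lambda_j(x)=0$.  The formulas
\[
(x,s)\mapsto H_i\bigl(x,s\lambda_j(x)\bigr),\qquad x\in D_i,
\]
therefore agree on overlaps.  They define a homotopy from the identity
to a map~$F_j$, which equals~$p$ wherever~$\lambda_j=1$.

Let~$K$ bound the norms of the differentials~$dH_i$ on the compact
sets~$\supp\varphi_i\times[0,1]$, for the metrics~$g+ds^2$ and~$g$.
The map~$x\mapsto(x,\lambda_j(x))$ is~$3$-Lipschitz from~$g_t$
to~$g+ds^2$.  Any point~$y$ sufficiently close to~$x$ lies in a
set~$D_i$ that also contains~$x$.  Hence
\[
\limsup_{y\to x}
\frac{\dist_g(F_j(x),F_j(y))}{\dist_{g_t}(x,y)}\le3K
\]
for every~$x$.  Applying this along minimizing geodesics, we see that
$L=3K$ will do.
\end{proof}

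\begin{proof}[Proof of Theorem~\ref{t:ls}]
Let~$\sigma$ be a Lipschitz~$k$-simplex in~$M$, with~$k\ge1$.  Almost
everywhere, the~$g$-Jacobian of~$F_j\circ\sigma$ is at most~$L^k$
times the~$g_t$-Jacobian of~$\sigma$.  It also vanishes almost
everywhere outside~$\sigma^{-1}(W_j)$, since~$F_j\circ\sigma$ is
constant there.  As the sets~$W_j$ have multiplicity at most~$m+1$, we
obtain
\[
\sum_{j=1}^N\vol_g(F_j\circ\sigma)\le(m+1)L^k\vol_{g_t}(\sigma).
\]
Summing over simplices, we find that for every~$k$-cycle~$z$, over
$\Z$ or~$\Z_2$, there is an index~$j$ with
\begin{equation}
\label{e:shrink}
\vol_g(F_j z)\le\frac{(m+1)L^k}{N}\vol_{g_t}(z)
\le\frac Ct\vol_{g_t}(z).
\end{equation}

The cycle~$F_jz$ is homologous to~$z$, and is freely homotopic to~$z$
if~$z$ is a loop.  The same estimate holds in every covering space
of~$M$, with the same constant: lift the homotopy of
Lemma~\ref{l:maps} starting from the identity, and note that a simplex
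has the same volume as its projection.  Applied to the cycles
representing~$q\alpha$, inequality~\eqref{e:shrink} also gives
$\|\alpha\|_g\le(C/t)\|\alpha\|_{g_t}$.  Thus
\[
\sys_k(g_t)\ge\frac tC\,\sys_k(g),\qquad 1\le k\le n .
\]
By~\eqref{e:pos} and~\eqref{e:vol}, a categorical partition with~$r$
parts now yields~$ct^r\le Ct^m$ for arbitrarily large~$t$.
Hence~$r\le m$.
\end{proof}

\begin{remark}
Dranishnikov~\cite{D} proved that~$\cat M\le(n+d)/2$
when~$\cd(\pi_1M)=d$.  Together with Theorem~\ref{t:ls}, this gives
another derivation of Theorem~\ref{t:cd}.  The argument of
Section~\ref{s:cd} uses neither result.
\end{remark}

\end{document}
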